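\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\cK}{\mathcal K}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ddt}{\frac{\mathrm d}{\mathrm dt}}
\newcommand{\hy}{\hat y}
\newcommand{\eps}{\varepsilon}
\let\al=\alpha
\let\Om=\Omega
\let\pa=\partial

\begin{document}

\title[Euler blow-up at a logarithmic threshold]{Blow-up solutions of $d$-dimensional incompressible Euler equations with velocity in $C^{1,1-2/d}$ up to a logarithm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study axisymmetric Euler flows without swirl in $\R^d$, $d\ge3$. Let $\al=1-2/d$, and let $L$ be nondecreasing with $\int^\infty(sL(s))^{-1/(1+\al)}\dd s<\infty$. We construct finite-energy solutions that blow up in finite time and whose initial vorticity is compactly supported, smooth off two points, and has modulus of continuity $\rho^\al L(|\log\rho|)$. This covers $\rho^\al|\log\rho|^\beta$ for every $\beta>\al$. The data come from a fixed-point argument, which gives each thin vortex tube the strength it must have when it later reaches the stagnation point.

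For $d=3$ the quantity $u^r/r$ is bounded from below along our solutions, and we prove that the integral condition is necessary for any blow-up with this property. With no assumption on the solution, we prove global regularity for the modulus $\rho^{1/3}|\log\rho|^{1/4}$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
This paper concerns the Euler equations of an incompressible fluid in $\R^d$, $d\geq3$:
\begin{equation}\label{Euler}
\pa_tu+u\cdot\nabla u+\nabla P=0,\qquad \operatorname{div}u=0,\qquad u|_{t=0}=u_0 .
\end{equation}
A divergence-free $u_0\in C^{1,\gamma}\cap L^2$, $0<\gamma<1$, generates a unique solution in this class on a maximal interval $[0,T_*)$. If $T_*<\infty$, we say that the solution blows up. In that case the vorticity matrix $\boldsymbol\omega=(\pa_iu_j-\pa_ju_i)$ satisfies $\int_0^{T_*}\|\boldsymbol\omega\|_{L^\infty}\dd t=\infty$; see \cite{BKM,Chemin,MB}.

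\subsection{Axisymmetric flows without swirl}
Write $r=|(x_1,\dots,x_{d-1})|$ and $z=x_d$. By a \emph{datum} we mean a field $u_0$ as above which has the form $u^r(r,z)e_r+u^z(r,z)e_z$ and has compactly supported vorticity. This form persists in time, and
\begin{equation}\label{transport}
\pa_t\Om+u\cdot\nabla\Om=0,\qquad\text{where}\quad \Om:=\omega/r^{d-2},\quad \omega:=\pa_ru^z-\pa_zu^r .
\end{equation}
Throughout the paper,
\[\al:=1-2/d .\]

For $d=3$, smooth data give global solutions by Ukhovskii and Yudovich \cite{UY}, and Danchin's theorem \cite{Danchin} covers $C^{1,\gamma}$ data with $\gamma>1/3$. Shao, Wei and Zhang \cite{SWZ} reached the endpoint: $C^{1,\al}$ data give global solutions when $3\le d\le6$.

In the opposite direction, Elgindi \cite{Elgindi} found singularities for $d=3$ and small $\gamma$; see also \cite{EGM,CMZ}. Drivas and Elgindi \cite{DE} conjectured blow-up for each $\gamma<1/3$. This was proved by Shkoller \cite{Shkoller}, by Chen \cite{Chen}, and by Shao, Wei, Zhang and Zhang \cite{SWZZ}. The last paper treats every $d\ge3$ and every fixed $\gamma<\al$. For $d=3$, Bang and Cheskidov \cite{BC} then produced one datum that blows up and lies in $C^{1,\gamma}$ for all $\gamma<1/3$. Along a sequence of radii, its vorticity exceeds $r^{1/3}$ by more than any power of $|\log r|$. Blow-up from smooth data has recently been obtained outside the swirl-free class, see for instance \cite{ABC,Zheng}, but this does not locate the threshold inside the class.

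\subsection{Main results}
Put $\ell(\rho):=\max\{1,\log(1/\rho)\}$. For a nondecreasing $L:[1,\infty)\to[1,\infty)$, let $C^{\al,L}$ be the space of bounded functions with
\[|f(x)-f(x')|\le C\,|x-x'|^\al\,L\big(\ell(|x-x'|)\big).\]
Our first result brings blow-up within a logarithm of the endpoint, in every dimension.

\begin{theorem}[Blow-up]\label{Thm.blowup}
Let $d\ge3$, and let $L$ be nondecreasing with
\begin{equation}\label{Osgood}
\int_1^\infty\frac{\dd s}{\big(sL(s)\big)^{1/(1+\al)}}<\infty .
\end{equation}
There is a datum $u_0\in L^2\cap\bigcap_{\gamma<\al}C^{1,\gamma}$ with $T_*<\infty$ and the following properties.
\begin{enumerate}
\item $\boldsymbol\omega_0\in C^{\al,L}$, and $u_0$ is smooth outside two points of the axis.
\item $\omega_0$ is odd in $z$ and nonnegative for $z>0$.
\item If $d=3$, then $u^r/r$ is bounded from below on $[0,T_*)\times\R^3$.
\end{enumerate}
\end{theorem}

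The next two results are converses in three dimensions. They require no parity or sign of $\omega_0$. We assume that
\begin{equation}\label{data3}
\begin{gathered}
d=3,\qquad L\text{ is nondecreasing},\qquad L(s)/\sqrt s\text{ is nonincreasing},\\
|\omega_0(r,z)|\le Cr^{1/3}L(\ell(r)).
\end{gathered}
\end{equation}
The last bound holds if $\boldsymbol\omega_0\in C^{1/3,L}$, because $\boldsymbol\omega_0$ vanishes on the axis.

\begin{theorem}[Necessity of the integral condition]\label{Thm.sharp}
Assume \eqref{data3} and $\int_1^\infty(sL(s))^{-3/4}\dd s=\infty$. If $T_*<\infty$, then the negative part of $u^r/r$ satisfies
\[\int_0^{T_*}\|(u^r/r)_-\|_{L^\infty}\dd t=\infty .\]
Hence, for $L$ as in \eqref{data3}, a blow-up solution with $\boldsymbol\omega_0\in C^{1/3,L}$ and $u^r/r$ bounded from below exists if and only if \eqref{Osgood} holds.
\end{theorem}

\begin{theorem}[Global regularity beyond the endpoint]\label{Thm.global}
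Assume \eqref{data3} and $\int_1^\infty s^{-3/4}L(s)^{-1}\dd s=\infty$. Then $T_*=\infty$.
\end{theorem}

\begin{remark}
We comment on the scope of these statements.
\begin{enumerate}
\item Condition \eqref{Osgood} holds for the moduli $\rho^\al|\log\rho|^\beta$ with $\beta>\al$. For
\[\big(\rho\,|\log\rho|\big)^{\al}\,\big(\log|\log\rho|\big)^{\kappa}\]
it holds exactly when $\kappa>1+\al$. Theorem \ref{Thm.blowup} thus improves the regularity of the data in \cite{SWZZ} for all $d$, and in \cite{BC} for $d=3$. Unlike \cite{SWZZ}, it gives no self-similar description of the singularity.
\item The lower bound on $u^r/r$ says that vortex lines shrink at most at a bounded rate. The exactly self-similar solutions of \cite{SWZZ} have $u^r\ge0$.
\item For $d=3$ and the modulus $\rho^{1/3}|\log\rho|^\beta$, all solutions are global if $\beta\le1/4$, and some blow up if $\beta>1/3$. For $1/4<\beta\le1/3$ we exclude blow-up only under the one-sided condition. We have not been able to remove that condition, and we prove no converse for $d\ge4$.
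\end{enumerate}
\end{remark}

Several ingredients come from earlier work. From \cite{SWZZ} we take the Newtonian potential in $\R^{d+4}$. Our profile $(r^{d-1}z)^{-\al}$ is the limiting case of the power law found there. The approximation of the velocity by a hyperbolic field follows Kiselev and \v Sver\'ak \cite{KS} and Elgindi \cite{Elgindi}. Cascades of rings appear in \cite{CMZ,BC}, and the dynamics on the axis is central in \cite{Chen,Shkoller}. Lemma \ref{Lem.weight}(3) combines Delort's symmetrization \cite{Delort} with a local form of the monotonicity of the height moment, due to Choi and Jeong \cite{CJ} and also used in \cite{BC}. The proof of Theorem \ref{Thm.sharp} is a first-contact argument in the spirit of \cite{KNV}.

\subsection{Organization of the paper}
Section \ref{Sec.road} sets up the fixed-point problem and reduces Theorem \ref{Thm.blowup} to Proposition \ref{Prop.main}. Section \ref{Sec.elliptic} contains the kernel estimates. Sections \ref{Sec.transport} and \ref{Sec.reg} prove the proposition. Theorems \ref{Thm.sharp} and \ref{Thm.global} are proved in Section \ref{Sec.global}, which can be read on its own.

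\section{A road-map of the proof: construction of the blow-up}\label{Sec.road}

\subsection{Stream function formulation}
In Sections \ref{Sec.road}--\ref{Sec.reg}, $\Om$ is odd in $z$, and we work in the invariant quadrant $\Pi_+=\{r>0,\,z>0\}$. For $x=(r,z)$ set
\[v=r^{d-1}z,\qquad \theta=r/z,\qquad y=\ell(|x|),\qquad \dd V=r^{d-2}\dd r\dd z .\]
Primes denote the same quantities at $x'$. The flow preserves $\dd V$, and $v^{-\al}\dd V=\theta^\al\dd r\dd z$. As in \cite[Section 2.1]{SWZZ},
\begin{equation}\label{u}
u^r=r(\psi+z\pa_z\psi),\qquad u^z=-z\big((d-1)\psi+r\pa_r\psi\big),
\end{equation}
where $-(\pa_r^2+\frac dr\pa_r+\pa_z^2+\frac2z\pa_z)\psi=r^{d-3}\Om/z$. This is a Poisson equation in $\R^{d+1}\times\R^3$, so
\begin{equation}\label{psi}
\psi(x)=\int_{\Pi_+}H(x,x')\,v'\Om(x')\dd V',\qquad H(x,x')=h_d\operatorname{avg}|X-X'|^{-d-2}.
\end{equation}
Here $h_d>0$, the two components of $X$ have lengths $r,z$, and the average is over all $X'$ whose components have lengths $r',z'$. The strain that the vorticity outside a ball induces at the origin is
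\[\Sigma(t,\rho):=\int_{|x'|>\rho}H(0,x')\,v'\Om(t,x')\dd V' .\]
The measure $H(0,x)v^{1-\al}\dd V$ is dilation invariant. We define $c_*>0$ by
\[c_*\int_{1<|x|<e}H(0,x)\,v^{1-\al}\dd V=1 .\]

The following heuristic, which the proofs do not use, explains \eqref{Osgood}. If $\Om\approx c_*w(y)v^{-\al}$ with $w$ slowly varying, then $\psi\approx\sigma(y):=\int_0^yw$. Particles on the axis obey $\dot y\approx(d-1)\sigma(y)$, so they reach the origin in finite time if $\int^\infty\dd y/\sigma<\infty$. Since the stream function $v\psi$ is nearly conserved, a particle arriving at depth $y$ started with a value of $v$ about $\sigma(y)$ times larger. It must therefore have had $v^\al\Om\approx\sigma^\al w$. Thus $L\approx\sigma^\al\sigma'$, that is, $\sigma\approx(yL)^{1/(1+\al)}$.

\subsection{The profile and the front}
Fix $\eps=10^{-4}/d$ and let $w_0(s)=(s^{-\al}L(s))^{1/(1+\al)}$. By \eqref{Osgood} and the monotonicity of $L$, we have $\sum_k\sup_{[2^k,2^{k+1}]}1/w_0<\infty$. Define
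\[\frac1{w(s)}=c\,\sup_{s'\ge1}\frac{\min\{s/s',s'/s\}^\eps}{w_0(s')}\quad(s\ge1),\qquad w=w(1)\text{ on }[0,1],\]
with $c>0$ so small that $w\ge1$. Then $\sum_k1/w(2^k)<\infty$ and $w\lesssim w_0$. Put $\sigma(s)=\int_0^sw$ and $L_1=\sigma^\al w$. For $s\ge1$,
\begin{equation}\label{w}
\begin{gathered}
|sw'|\le\eps w,\qquad 1\le w\lesssim s^\eps,\qquad 1-\eps\le\frac{sw}{\sigma}\le1+\eps,\\
\int_1^\infty\frac{\dd s}{\sigma}<\infty,\qquad L_1\lesssim\min\{L,s^{\al+2\eps}\}.
\end{gathered}
\end{equation}
In particular $\sigma(s/4)\ge\sigma(s)/16$, and $L_1$ is increasing with $L_1(2s)\lesssim L_1(s)$.

We shall maintain the profile for $y\lesssim Y(t)$, where the \emph{front} $Y$ solves
\[\dot Y=10^{-4}\sigma(Y),\qquad Y(0)=Y_0 .\]
It reaches infinity at time $T=10^4\int_{Y_0}^\infty\dd s/\sigma$, and $T\to0$ as $Y_0\to\infty$.

\subsection{A fixed-point formulation}
Take a smooth Whitney partition of unity $\{\chi_i\}$ of $\Pi_+$. Thus $\chi_i\geq0$ is supported in the disc of radius $\frac1{10}\min\{r_i,z_i\}$ about a point $x_i=(r_i,z_i)$, these discs have bounded overlap, and $|\nabla\chi_i|\lesssim1/\min\{r_i,z_i\}$. Given $A\ge1$ and $0<T'<T$, consider the finite set
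\[\mathcal J=\{i:\ |x_i|\le1,\ z_i\ge e^{-3Y_0},\ r_i\ge e^{-Y(T')^2}\}\]
and the data
\begin{equation}\label{data}
\Om_0=v^{-\al}\sum_{i}c_i\chi_i,\qquad 0\le c_i\le AL_1(\ell(r_i)),\qquad c_i=0\text{ for }i\notin\mathcal J .
\end{equation}
Their vorticities are smooth and compactly supported. If one of them blows up, then $d\geq7$ by \cite{UY,SWZ}, and it already proves Theorem \ref{Thm.blowup}. \emph{We therefore assume that all data \eqref{data} give global solutions.} These are smooth and depend continuously on $c=(c_i)$.

To every index $i$ we attach a \emph{marker} $\tilde x_i(t)=(\tilde r_i,\tilde z_i)$. It moves with the velocity linearized at the axis:
\[\dot{\tilde z}_i=u^z(t,0,\tilde z_i),\qquad \dot{\tilde r}_i=\pa_ru^r(t,0,\tilde z_i)\,\tilde r_i,\qquad \tilde x_i(0)=x_i .\]
Let
\[\lambda(x)=\log\theta+\sqrt y,\qquad \Lambda_i(t)=\max_{s\le t}\lambda(\tilde x_i(s)).\]
The \emph{release time} $t_i$ is the first $t\in[0,T']$ with $t+\Lambda_i(t)\ge0$, or $T'$ if there is none. It is continuous in $c$, because $t+\Lambda_i(t)$ increases at least at unit rate. Fix a Lipschitz function $\eta:\R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. With $y_i=y(\tilde x_i(t_i))$, define
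\begin{equation}\label{map}
\begin{gathered}
c_i^\sharp=c_*w(y_i)\Big(\frac{v(x_i)}{v(\tilde x_i(t_i))}\Big)^\al,\qquad
\eta_i=\eta\Big(\frac{y_i}{Y(t_i)}\Big)\,\eta\big(-\Lambda_i(t_i)\big),\\
\mathcal T_i(c)=\min\big\{AL_1(\ell(r_i)),\ \eta_ic_i^\sharp\big\}\qquad(i\in\mathcal J).
\end{gathered}
\end{equation}
The map $\mathcal T$ is continuous from the box in \eqref{data} to itself. By Brouwer's theorem it has a fixed point.

\begin{proposition}\label{Prop.main}
There are $A$ and $Y_0$ such that, for every $T'<T$, every fixed point has the following properties.
\begin{enumerate}
\item $\pa_ru^r(t,0,0)\ge\sigma(Y(t))/40$ for $0\le t\le T'$.
\item If $c_i,c_j\ne0$ and $r_i,r_j\le\delta$, then $|z_i-z_j|=o(1)$ as $\delta\to0$, uniformly in $T'$.
\item If $d=3$, then $u^r/r$ is bounded from below on $[0,T']$, uniformly in $T'$.
\end{enumerate}
\end{proposition}

\subsection{Proof of Theorem \ref{Thm.blowup}}
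The vorticities in \eqref{data} are supported in $\{|x|\le2\}$ and satisfy
\begin{equation}\label{modulus}
|\omega_0|+r|\nabla\omega_0|\le C(A,Y_0)\,r^\al L_1(\ell(r)).
\end{equation}
Use the gradient bound for two points at distance at most $r/2$, and the size bound otherwise. This shows that $\boldsymbol\omega_0$ is bounded in $C^{\al,L_1}\subset C^{\al,L}$, uniformly in $T'$.

Let $u^{(k)}$ come from fixed points with $T'=T_k\uparrow T$. Along a subsequence every coefficient $c_i$ converges, and $u_0^{(k)}\to u_0$ in $L^2\cap C^{1,\gamma}$ for all $\gamma<\al$. By Proposition \ref{Prop.main}(2), the cells with nonzero limiting coefficient accumulate at no more than one point of $\overline{\Pi_+}$. Together with elliptic regularity, this gives (1) and (2).

Let $u$ be the solution with datum $u_0$. For $t_1<T_*$ we have $u^{(k)}\to u$ in $C([0,t_1];C^1)$. Indeed, the energy estimate gives convergence in $L^2$. As long as $\|\nabla u^{(k)}\|_\infty\le\|\nabla u\|_\infty+1$, the $C^{1,\gamma}$ norms stay bounded, and interpolation closes a continuity argument. If $T_*>T$, this contradicts Proposition \ref{Prop.main}(1) at $t=T_k$. So $T_*\le T$, and (3) follows from Proposition \ref{Prop.main}(3). \qed

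\subsection{Notations and conventions}
In Sections \ref{Sec.elliptic} and \ref{Sec.transport}, the constants $C$ and those implicit in $\lesssim$, $\sim$ and $O(\cdot)$ depend only on $d$ and $w$. We choose parameters in the order $C_1,A,B,y_*,Y_0$. The letter $K$ denotes constants that may also depend on $C_1,A,B,y_*$, but not on $Y_0$ or $T'$. Since $Y_0$ is chosen last, we may assume
\begin{equation}\label{small}
Y_0\ge K\qquad\text{and}\qquad KT^{1/10}\le1
\end{equation}
for each such $K$. We write $\hy=\min\{y,Y(t)\}$. For functions of $\rho$ we take $y=\ell(\rho)$, and we evaluate them at a point $x$ by setting $\rho=|x|$.

\section{Analysis of the elliptic equation}\label{Sec.elliptic}
Let $\Delta=|x-x'|$, and define
\[\cK(x,x')=\frac{|x|\,v'}{\Delta\,(r'+\Delta)^d(z'+\Delta)^2},\qquad \cK f(x)=\int_{\Pi_+}\cK(x,x')f(x')\dd V' .\]
This kernel is homogeneous of degree $-2$.

\begin{lemma}\label{Lem.kernel}
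For $k=1,2$,
\begin{equation}\label{H}
|x|v'H\lesssim(\min\{r',z'\}+\Delta)\,\cK,\qquad |x|v'|\nabla^k_xH|\lesssim\Delta^{1-k}\cK .
\end{equation}
Consequently,
\begin{equation}\label{key}
|\psi(x)-\Sigma(|x|)|+|x||\nabla\psi(x)|\lesssim\cK|\Om|(x).
\end{equation}
\end{lemma}

\begin{proof}
In the average \eqref{psi}, the proportion of $X'$ within distance $R$ of $X$ is zero for $R<\Delta$. In general it is at most $C(\frac R{r'+R})^d(\frac R{z'+R})^2$. Hence, for $k=0,1,2$,
\[|\nabla_x^kH|\lesssim\sum_{R=2^j\Delta,\ j\ge0}R^{-k}(r'+R)^{-d}(z'+R)^{-2}.\]
The terms decay geometrically if $k\ge1$. If $k=0$, they do so once $R\ge\min\{r',z'\}$. This proves \eqref{H} and the gradient bound in \eqref{key}.

It remains to see that $v'|H(x,x')-H(0,x')\mathbf 1_{|x'|>|x|}|\lesssim\cK$. For $|x'|\le2|x|$ each term is bounded separately. For $|x'|\ge2|x|$ the mean value theorem gives the bound $Cv'|x||x'|^{-d-3}\sim\cK$.
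\end{proof}

\begin{lemma}\label{Lem.density}
Let $|x|=1$ and $\Om_\sharp=v^{-\al}(1+\theta^{-\al/2})$. The density of $\cK(x,x')\Om_\sharp(x')\dd V'$ with respect to $\dd r'\dd z'$ is at most a constant times
\[\Delta^{\al/2-2}+\Delta^{-1}(z'+\Delta)^{-1-\al}\quad\text{if }\tfrac12\le|x'|\le2,\qquad |x'|^{-2}\min\{|x'|,|x'|^{-1}\}\quad\text{otherwise}.\]
In particular, $\cK(\Om_\sharp\mathbf 1_{\theta\le\Theta})\lesssim\min\{1+\theta,\Theta\}^\al$ for $\Theta\ge1$.
\end{lemma}

\begin{proof}
The density is $\cK\cdot(\theta'^\al+\theta'^{\al/2})$. For $|x'|\sim1$, use $\cK\le z'\Delta^{-1}(r'+\Delta)^{-1}(z'+\Delta)^{-2}$ and distinguish $z'\ge r'$ from $z'\le r'$. In the remaining region $\Delta\sim\max\{1,|x'|\}$ and $v'(\theta'^\al+\theta'^{\al/2})\lesssim|x'|^d$. The last claim follows by integration, since $z'+\Delta\gtrsim\max\{z,1/\Theta\}$ when $|x'|\sim1$ and $\theta'\le\Theta$.
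\end{proof}

Distant annuli thus contribute geometrically little. We may therefore pull powers of $y$, $\hy$ and $w(\hy)$ out of such integrals at the cost of a constant.

Vorticity that has been flattened onto the plane $z=0$ may roll up, and we control it only in $L^1$. The weights are
\[g_\rho(x)=\frac z{r^3}\Big(\frac\rho{|x|}+\frac{|x|}\rho\Big)^{-1/2},\qquad\rho>0 .\]
Call $x$ and $x'$ \emph{close} if $\Delta\le c_0\min\{r,r'\}$. Let $G=vv'H$, which is symmetric, and let $U(x,x')=r^{2-d}(\pa_zG,-\pa_rG)$. Then $u=\int U\,\Om'\dd V'$.

\begin{lemma}\label{Lem.weight}
If $c_0=c_0(d)$ is small enough, the following hold for all $\rho>0$.
\begin{enumerate}
\item If $x,x'$ are not close, then $\cK(x,x')\lesssim g_{|x|}(x')\,r'/|x'|$.
\item For each $x'$,
\[\int_{x\text{ close to }x'}g_\rho(x)\,\frac z{|x|}\,\cK(x,x')\dd r\dd z\lesssim g_\rho(x').\]
\item If $x,x'$ are close, then
\[U(x,x')\cdot\nabla g_\rho(x)+U(x',x)\cdot\nabla g_\rho(x')\le C\,g_\rho(x)\,g_{|x|}(x').\]
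\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $|x|=1$. Since $\Delta\gtrsim r'$, we have $\cK\lesssim z'r'^{-2}$ for $|x'|\sim1$. Otherwise $\cK\lesssim v'\min\{1,|x'|^{-d-3}\}$, which is enough.

(2) For close points $r\sim r'$ and $|x|\sim|x'|$. The integrand is at most
\[Cg_\rho(x')\frac{z^2}{r'\Delta(z'+\Delta)^2}\le \frac{Cg_\rho(x')}{r'\Delta}.\]

(3) Write $g=g_\rho$ and $\mathsf V=r^{2-d}(-\pa_zg,\pa_rg)=(-p,-zq)$. The left side equals $\cD G$, where $\cD=\mathsf V(x)\cdot\nabla_x+\mathsf V(x')\cdot\nabla_{x'}$. Differentiation gives $p\sim r^{2-d}g/z$ and $q\sim p/r$, both positive. After a dilation, and multiplication of $g$ by a constant, we may assume $r=p(x)=1$. Near $x$, the functions $p$ and $q$ are then comparable to $1$ and have bounded derivatives of order one and two. They are even in $z$. The identity $\operatorname{div}(r^{d-2}\mathsf V)=0$ gives $\pa_rp=-(d-2)-q+O(z)$ at $x$.

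Let $Q_\tau=\Delta^2+4\tau zz'$. The cosine of the angle in $\R^3$ is uniformly distributed, so for some $c>0$
\begin{equation}\label{G}
G=c\,(rr')^{\frac d2-2}zz'\int_0^1F\Big(\frac{Q_\tau}{rr'}\Big)\dd\tau=\frac c4(rr')^{\frac d2-1}\int_{Q_0/rr'}^{Q_1/rr'}F(s)\dd s,
\end{equation}
where
\[F(s)=\int_0^\pi\frac{\sin^{d-1}\phi\dd\phi}{(s+2-2\cos\phi)^{d/2+1}}.\]
The substitution $\phi=\sqrt s\,\phi'$ shows that $F(s)\lesssim1/s$ and that $sF'/F\to-1$ as $s\to0$.

Suppose first that $z\le c_1$, and take $c_0=c_1/2$. With errors that tend to zero with $c_1$, uniformly in $\tau$,
\begin{gather*}
\cD\log(rr')=-2+o(1),\qquad \cD\log(zz')=-2q+o(1),\\
\cD\log Q_\tau=-2q+2(d-2+2q)\frac{(r-r')^2}{Q_\tau}+o(1).
\end{gather*}
Therefore
\[\cD\log\Big[(rr')^{\frac d2-2}zz'F\Big(\frac{Q_\tau}{rr'}\Big)\Big]\le-(d-2)+o(1).\]
We fix $c_1$ so small that this is negative. Then $\cD G\le0$.

If $z\ge c_1$, use the second formula in \eqref{G}. We have $\cD(rr')<0$ and $|\cD\log(Q_\tau/rr')|\lesssim z$. Hence $\cD G\le Cz$. This suffices, since $g(x)\sim z$ and $g_{|x|}(x')\gtrsim1$.
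\end{proof}

\section{Analysis of the transport equation}\label{Sec.transport}
We fix $T'$ and a fixed point of $\mathcal T$, and prove Proposition \ref{Prop.main}(1).

\subsection{Good trajectories and the bootstrap}
We first define a function $b\in[0,1]$ that records the loss of pointwise control of a trajectory $X(t)$:
\begin{equation}\label{b}
\begin{gathered}
b(t,X(t))=\min\Big\{1,\ \max_{s\le t}\,\log_+\frac{\theta}{\hy^{1/10}}\,(s,X(s))+\int_0^t(WN)(s,X(s))\dd s\Big\},\\
W=\hy^{1/4}(1+\theta^{-\al/2}),\qquad N(t,x)=\int_{x'\text{ close to }x}\cK(x,x')\,(b\Om)(t,x')\dd V' .
\end{gathered}
\end{equation}
The right side is monotone in $b$, so iteration from $b=0$ converges to a solution. As $\Om$ is smooth and compactly supported in $\Pi_+$, the function $N$ is bounded and vanishes near the axis and near infinity. Hence $b$ is Lipschitz and nondecreasing along trajectories, and it vanishes where $\theta$ is small.

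A trajectory is \emph{good} at time $t$ if $b<1$ there. In that case $\int_0^tWN<1$, and $\theta\le e\hy^{1/10}$ on $[0,t]$. To measure both the vorticity and the volume of the remaining fluid, put
\[m=v^{-\al}\frac{z^2}{|x|^2},\qquad I(t,\rho)=\int g_\rho\,b\,(\Om+m)\dd V .\]
We shall prove the following bounds on $[0,T']$:
\begin{align}
v^\al\Om&\le C_1\big(w(\hy)+Ay^{-1}\theta^{-\al/2}\big)&&\text{where }b<1,\label{B1}\\
I(t,\rho)&\le B\,\hy^{-1/10}&&\text{for all }\rho>0,\label{B2}\\
\Sigma(t,\rho)&\ge\sigma(\hy)/40&&\text{whenever }\hy\ge y_*.\label{B3}
\end{align}
Since $\pa_ru^r(t,0,0)=\Sigma(t,0)$, the last bound gives Proposition \ref{Prop.main}(1).

Assume that \eqref{B1}--\eqref{B3} hold for $t<t_*$, where $0\le t_*\le T'$. We show that they hold for $t\le t_*$ with a factor $2$ to spare. They then persist a little beyond $t_*$. Indeed, $\Om$ has compact support, the set of good trajectories decreases, $I$ is Lipschitz in $t$ uniformly in $\rho$, and \eqref{B3} need only be checked for $y_*\le y\le Y$. In the rest of the section $t\le t_*$.

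Apply Lemma \ref{Lem.density} to $(1-b)\Om$ and Lemma \ref{Lem.weight}(1) to $b\Om$. This gives
\begin{equation}\label{KOm}
\cK\Om\le CC_1w(\hy)+K+N\quad\text{if }\theta\le1,\qquad \cK\Om\le K\hy^{1/5}+N\quad\text{everywhere}.
\end{equation}
By \eqref{u} and \eqref{key},
\begin{equation}\label{hyp}
|u^r/r-\Sigma|+|u^z/z+(d-1)\Sigma|\le K\hy^{1/5}+CN .
\end{equation}
Let $u_{\rm cl}(x)=\int_{x'\text{ close to }x}U\,b'\Om'\dd V'$. Then $u-u_{\rm cl}$ satisfies \eqref{hyp} without the term $N$, because the omitted vorticity contributes at most $CI$ to $\Sigma$. From \eqref{KOm} on the axis, and from $\int\Om\dd V\lesssim A$, we also get
\begin{equation}\label{Sig}
0\le\Sigma(t,\rho/e)-\Sigma(t,\rho)\le Kw(\hy),\qquad 0\le\Sigma(t,1)\le CA .
\end{equation}
By \eqref{B3} and \eqref{hyp}, every trajectory satisfies
\begin{equation}\label{traj}
\ddt\log r,\ \ddt\log\frac1z\ \ge\ \frac{\sigma(\hy)}{50}-K-CN,\qquad \Big|\ddt\log v\Big|\le K\hy^{1/5}+CN .
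\end{equation}
Using \eqref{small}, we obtain three facts about a trajectory while it is good.
\begin{itemize}
\item[(G1)] $\log r$, $\log(1/z)$ and $\log\theta$ never decrease by more than $C$.
\item[(G2)] If $y(X(0))\lesssim1$, then $\log r$ and $\log z$ vary by at most $C$. Indeed, their derivatives are bounded by $Ky^2+CN$.
\item[(G3)] Where $y\ge Y/4$, we have $\ddt\log(1/z)\ge10\dot Y-CN$. Since $y\ge\log(1/z)-C\log Y$, a trajectory with $\log(1/z)\ge Y-C$ at some time has $y>Y/2$ from then on.
\end{itemize}
Markers obey the same differential inequalities, with $N=0$ and with $y$ evaluated at $(0,\tilde z_i)$.

\subsection{Pointwise bounds along good trajectories}
If $t_i>0$, then $\lambda(\tilde x_i)\le0$ on $[0,t_i]$. On that interval the marker therefore satisfies $\theta\le e^{-\sqrt y}$ and $y=\ell(\tilde z_i)+O(1)$. By (G1), in all cases
\begin{equation}\label{release}
\lambda(\tilde x_i(t_i))\ge-C\qquad\text{if }\eta_i\ne0\text{ and }t_i\le t_* .
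\end{equation}

\begin{lemma}\label{Lem.marker}
Let $X=(r,z)$ start in $\operatorname{supp}\chi_i$ and be good at time $t\le t_i$. Let $P=y(\tilde x_i(t))$. Then $r\sim\tilde r_i$ and $z\sim\tilde z_i$ at time $t$, and
\[E(t):=\Big|\log\frac{v(X(t))}{v(X(0))}-\log\frac{v(\tilde x_i(t))}{v(x_i)}\Big|\lesssim P^{-1/4}.\]
\end{lemma}

\begin{proof}
The claim is trivial if $t_i=0$, and it follows from (G2) if $P$ is bounded. So let $t_i>0$, and let $P$ exceed a large constant.

Let $x^*=(0,z^*)$ and $\delta=|x-x^*|/z^*\le1/4$. We claim that
\begin{equation}\label{Holder}
\begin{aligned}
|\psi(x)-\psi(x^*)|&\le Ky^\eps\delta+CN(x),\\
z^*|\nabla\psi(x)-\nabla\psi(x^*)|&\le Ky^\eps\delta^{\al/2}+CN(x).
\end{aligned}
\end{equation}
Measure lengths in units of $z^*$, and put $\Delta^*=|x'-x^*|$. By \eqref{H}, the kernels of the two differences are bounded by $\cK(x,x')+\cK(x^*,x')$ times $C\delta$ and $C\min\{1,\delta/\Delta^*\}$, respectively. Here we use the mean value theorem for $\Delta^*\ge2\delta$, and $r'+\Delta\lesssim\delta$ otherwise. The first bound now follows from \eqref{KOm}. In the second, $(1-b)\Om$ contributes at most $Ky^\eps\delta^{\al/2}$ by Lemma \ref{Lem.density}. Since $r'\le\Delta^*$, the part $b\Om$ contributes at most $C\delta I+CN$ by Lemma \ref{Lem.weight}(1). This proves \eqref{Holder}.

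Let $\Theta=\theta(\tilde x_i(t))\le e^{-\sqrt P}$ and $D=|\log(z/\tilde z_i)|$. By (G1), the marker has $y\lesssim P$ and $\theta\lesssim\Theta$ on $[0,t]$. Also $D(0)\lesssim\Theta$ and $E(0)=0$. As long as $D,E\le1/10$, the coordinates of $X$ and $\tilde x_i$ are comparable. Then \eqref{u}, \eqref{KOm}, \eqref{Holder} and $\int WN<1$ give
\[\dot D\le KP^\eps(D+\Theta)+CN,\qquad \dot E\le KP^\eps(D+\Theta)^{\al/2}+CN,\qquad \int N\lesssim\Theta^{\al/2}.\]
By Gr\"onwall's inequality and \eqref{small}, $D\lesssim e^{P^\eps}\Theta^{\al/2}$. Hence $D+E\lesssim e^{-\al^2\sqrt P/8}$. So $D$ and $E$ never reach $1/10$, and the lemma follows.
\end{proof}

For a trajectory $X$ put $\kappa=\big(v(X(t))/v(X(0))\big)^\al$. By \eqref{transport},
\begin{equation}\label{sum}
(v^\al\Om)(t,X(t))=\sum_i\chi_i(X(0))\,c_i\,\kappa .
\end{equation}

\begin{lemma}\label{Lem.profile}
Let $X$ start in $\operatorname{supp}\chi_i$ and be good at time $t$. The following hold at $X(t)$.
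\begin{enumerate}
\item If $t_i>0$ and $t\le t_i$, then $\lambda\le C$ and $c_i\kappa\lesssim Ay^{-1}\theta^{-\al/2}$.
\item If $t\ge t_i$ and $\eta_i\ne0$, then $|y-y_i|\lesssim\sqrt{y_i}$, $y\le3Y$, and
\[c_i^\sharp\kappa=c_*w(y)\exp O(y^{-1/4}).\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The bound on $\lambda$ follows from Lemma \ref{Lem.marker}. For the second bound we may assume $i\in\mathcal J$. Let $P$ and $\Theta$ be as in the previous proof. By \eqref{KOm} and \eqref{small}, $\log v$ changes by at most $P^\eps$ along the marker. Thus $\kappa\lesssim e^{P^\eps}$, and $\ell(r_i)\le\ell(v(x_i))\lesssim P+\log(1/\Theta)$. Since $L_1(s)\lesssim s$ and $\Theta\le e^{-\sqrt P}$,
\[c_i\kappa\lesssim A\big(P+\log(1/\Theta)\big)e^{P^\eps}\lesssim AP^{-1}\Theta^{-\al/2}.\]

(2) At time $t_i$, Lemma \ref{Lem.marker} and \eqref{release} give $y=y_i+O(1)$ and $\log\theta\ge-\sqrt{y_i}-C$. On $[t_i,t]$ we have $\log\theta\le1+\frac1{10}\log y$. By (G1), each of $\log r$ and $\log z$ changes by at most $C(\sqrt{y_i}+\log y)$. Hence $|y-y_i|\lesssim\sqrt{y_i}$ on $[t_i,t]$. As $y_i\le2Y(t_i)$, we get $y\le3Y$ and $\hy\sim y_i$ there.

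Integrating the first inequality in \eqref{traj} yields $y_i(t-t_i)\lesssim\sqrt{y_i}$. So
\[t-t_i\lesssim\min\{T,y_i^{-1/2}\}\le T^{1/10}y_i^{-9/20}.\]
Also $\int_{t_i}^tN\lesssim y_i^{-1/4}$. By the second inequality in \eqref{traj}, $\log v$ changes by $O(y_i^{-1/4})$ on $[t_i,t]$. Now combine this with \eqref{map} and with Lemma \ref{Lem.marker} at time $t_i$.
\end{proof}

Since $c_i\le\eta_ic_i^\sharp$, Lemma \ref{Lem.profile} and \eqref{sum} prove \eqref{B1} with a constant $C$ in place of $C_1$. We fix $C_1=2C$, which depends only on $d$ and $w$.

\subsection{Estimate of the remaining fluid}
\begin{lemma}\label{Lem.bad}
We have $I(t,\rho)\le CA\,\hy^{-1/10}$ for all $\rho>0$.
\end{lemma}

\begin{proof}
Write $g=g_\rho$, and let $\dot b$ be the material derivative. Then
\[\pa_tI=\int b\Om\,u\cdot\nabla g\dd V+\int b\,u\cdot\nabla(gm)\dd V+\int g(\Om+m)\,\dot b\dd V=:I_1+I_2+I_3 .\]
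Let $\cH=r\pa_r-(d-1)z\pa_z$. One checks that $\cH g\le-g$ and $\cH m\le0$. Moreover, $r\pa_r$ and $z\pa_z$ applied to $\log g$ or $\log m$ give bounded functions.

In $I_1$, use \eqref{hyp} for $u-u_{\rm cl}$. Symmetrize the contribution of $u_{\rm cl}$, and apply Lemma \ref{Lem.weight}(3) and \eqref{B2}. We get
\[I_1\le\int(-\Sigma+K\hy^{1/5})\,g\,b\Om\dd V .\]
In $I_2$, use \eqref{hyp} for $u$. Since $r^{d-2}m\le z/|x|$, Lemma \ref{Lem.weight}(2) gives $\int gmN\dd V\lesssim\int g\,b\Om\dd V$. Hence
\[I_2\le\int(-\Sigma+K\hy^{1/5})\,g\,bm\dd V+C\int g\,b\Om\dd V .\]
For $I_3$, \eqref{b} and \eqref{hyp} give
\[\dot b\le\mathbf 1_{b<1}\Big(CWN+\mathbf 1_{\theta\ge\hy^{1/10}}\,(C\Sigma+K\hy^{1/5})\Big).\]
Where $b<1$, \eqref{B1} and $\theta\le e\hy^{1/10}$ imply $r^{d-2}(\Om+m)W\le K\hy^{1/2}z/|x|$. So Lemma \ref{Lem.weight}(2) applies again. With $\mathcal F=\{b<1,\ \theta\ge\hy^{1/10}\}$, we arrive at
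\begin{equation}\label{dI}
\pa_tI\le\int(-\Sigma+K\hy^{1/2})\,g\,b(\Om+m)\dd V+\int_{\mathcal F}(C\Sigma+K\hy^{1/5})\,g(\Om+m)\dd V .
\end{equation}
The same proof gives \eqref{dI} with $m$ deleted from both sides.

Let $P=\min\{\ell(\rho),Y(t)\}$ and $\Sigma_0=\Sigma(t,\rho)$. Consider the region where $j\le|\log(|x|/\rho)|\le j+1$. There $|\Sigma-\Sigma_0|\le K(1+j)(P+j)^\eps$ by \eqref{Sig}. By \eqref{B2}, this region contributes at most $Ke^{-j/2}$ to $I$. By \eqref{B1}, its contribution to $\int_{\mathcal F}g(\Om+m)\dd V$ is at most
\begin{equation}\label{flat}
CAe^{-j/2}w(\hy)\,\hy^{-(2-\al)/10}\le CAe^{-j/2}\,\hy^{-1/10}.
\end{equation}
Splitting the first integral in \eqref{dI} at $j=\sqrt P$, we find
\[\pa_tI\le-\Sigma_0\big(I-CAP^{-1/10}-Ke^{-\sqrt P/4}\big)+KP^{3/4}.\]
Since $0\le\dot P\le\sigma(P)$, the function $\tilde I=P^{1/10}I$ satisfies
\[\pa_t\tilde I\le-\Sigma_0\big(\tilde I-CA-K/P\big)+KP^{9/10}.\]
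Suppose that $\ell(\rho)\ge K'$ for a suitable constant $K'$ of type $K$. Then $P\ge K'$ at all times and $\Sigma_0\ge P/40$, so $\pa_t\tilde I\le-\Sigma_0(\tilde I-CA-1)$. If instead $\ell(\rho)<K'$, then $\pa_t\tilde I\le K$.

Finally, cells meeting $\{\theta\ge1\}$ have $t_i=0$. Hence $v^\al\Om_0\lesssim w(\hy)$ on that set, and the computation \eqref{flat} gives $\tilde I(0)\le C$. In both cases we conclude that $\tilde I\le CA$.
\end{proof}

With $B=2CA$, this improves \eqref{B2}.

\subsection{Lower bound for the strain}
Call $i\in\mathcal J$ \emph{uncapped} if $c_i=\eta_ic_i^\sharp$.

\begin{lemma}\label{Lem.strain}
Suppose that all $i\in\mathcal J$ with $t_i\le t$ are uncapped. Then at time $t$, for $y=\ell(z)\le Y/4$,
\[|\Sigma(t,z)-\sigma(y)|\le K_0\,y^{1-\eps},\qquad |z\pa_z\psi(t,0,z)+w(y)|\le K_0,\]
where $K_0$ depends only on $d,w,A,B$.
\end{lemma}

\begin{proof}
Let $\mathcal R=\{C_2\le y\le Y/2,\ \lambda\ge\frac12\sqrt y\}$, with $C_2$ large. Let $X$ be good at time $t$, with $X(t)\in\mathcal R$ and $X(0)\in\operatorname{supp}\chi_i$. We check that $i\in\mathcal J$, $t_i\le t$ and $\eta_i=1$.
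\begin{itemize}
\item By Lemma \ref{Lem.profile}(1), either $t_i=0$ or $t_i<t$. Hence $\Lambda_i(t_i)\ge-1$.
\item By (G3) and Lemma \ref{Lem.marker}, $y_i\le Y(t_i)$ and $z_i\ge e^{-3Y_0}$.
\item By (G2), $|x_i|\le1$.
\item By \eqref{traj}, $\log(1/v(X(0)))\lesssim Y(t)$. Hence $r_i\ge e^{-Y(T')^2}$.
\end{itemize}
So $c_i=c_i^\sharp$. By Lemma \ref{Lem.profile}(2) and \eqref{sum},
\[\Om=\bar\Om\,\big(1+O(y^{-1/4})\big)\quad\text{on }\mathcal R\cap\{b<1\},\qquad \bar\Om:=c_*w(y)\,v^{-\al}\mathbf 1_{|x|\le1}.\]
Together with \eqref{B1}, this gives
\[|\Om-\bar\Om|\le b\Om+K_0\,y^\eps f\,\Om_\sharp,\qquad f:=y^{-1/4}+b+\mathbf 1_{\mathcal R^c}.\]

On an annulus $|x|\sim\rho$ we have $g_\rho m\dd V\gtrsim\rho^{-5}z^3\dd r\dd z$. Split at $z=\rho y^{-1/40}$ and use \eqref{B2}. This shows that the mean of $f$ over the annulus is at most $K_0y^{-1/40}$ if $y\le Y/3$. For $x$ on the axis, the density in Lemma \ref{Lem.density} is locally in $L^{1+\al/8}$, and the conjugate exponent is at most $25$. H\"older's inequality on each annulus, and Lemma \ref{Lem.weight}(1) for $b\Om$, give
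\begin{equation}\label{diff}
\cK|\Om-\bar\Om|(0,z)\le K_0\,y^{\eps-1/1000}\le K_0\,y^{-\eps}\qquad(y\le Y/4).
\end{equation}
The strain generated by $\bar\Om$ outside the ball of radius $z$ is $\sigma(y)+O(1)$. Summing \eqref{diff} over dyadic scales proves the first claim.

For the second, let $\psi_R(z)=c_*\int_{|x'|<R}H((0,z),x')\,v'^{1-\al}\dd V'$. It depends only on $z/R$. Hence $z\pa_z\psi_R=-R\pa_R\psi_R\to-1$ as $R\to\infty$, by the choice of $c_*$. Thus
\[c_*\int z\pa_zH((0,z),x')\,v'^{1-\al}\dd V'=-1 .\]
Moreover $|w(y')\mathbf 1_{|x'|\le1}-w(y)|\lesssim1+|\log(|x'|/z)|$. By Lemma \ref{Lem.density}, $\bar\Om$ contributes $-w(y)+O(1)$ to $z\pa_z\psi$. Now use \eqref{diff} again.
\end{proof}

Let $z(t)$ be the trajectory on the axis starting at $z_0>0$, and put $\mu=\pa\log z_0/\pa\log z(t)$. By \eqref{u}, $\ddt\log\mu=(d-1)z\pa_z\psi$. A marker riding on this trajectory has $v(\tilde x_i(t))/v(x_i)=\mu$.

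\begin{lemma}\label{Lem.axis}
Suppose that all $i\in\mathcal J$ with $t_i<t$ are uncapped. If a trajectory on the axis has $y(t)\le3Y(t)$, then
\[\mu(t)\sim\sigma(y(0))/\sigma(y(t)).\]
\end{lemma}

\begin{proof}
Where $1<y\le Y/4$, Lemma \ref{Lem.strain}, \eqref{key} and \eqref{KOm} give
\[\Big|\ddt\log\big(\mu\sigma(y)\big)\Big|=(d-1)\Big|z\pa_z\psi+\frac w\sigma\psi\Big|\le K .\]
The bound by $K$ also holds where $y=1$. By (G3), the times with $y\ge Y/4$, if any, form an interval $[t',t]$, and $10(Y(t)-Y(t'))\le3Y(t)$. On this interval $y\sim Y\sim Y(t)$, and $t-t'\lesssim Y/\sigma(Y)\sim1/w(Y)$. By \eqref{KOm}, $\log\mu$ changes there by at most $(Cw(Y)+K)(t-t')\lesssim1$. We conclude with \eqref{small}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop.main}(1)]
We show that all $i\in\mathcal J$ with $t_i\le t_*$ are uncapped, by induction over the finitely many release times. We may assume $\eta_i\ne0$, so that $y_i\le2Y(t_i)$. If $t_i=0$, then $c_i^\sharp=c_*w(y_i)$. If $t_i>0$, Lemma \ref{Lem.axis} gives $c_i^\sharp\lesssim w(y_i)\sigma(y_i)^\al$. By (G1), $y_i\le\ell(\tilde r_i(t_i))\le\ell(r_i)+C$. In both cases
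\[c_i^\sharp\le CL_1(\ell(r_i)),\]
with $C$ depending only on $d$ and $w$. We take $A$ larger than this constant, which completes the induction.

Lemma \ref{Lem.strain} now applies for all $t\le t_*$. If $y_*$ is large in terms of $K_0$ and $\hy\ge y_*$, then
\[\Sigma(t,\rho)\ge\Sigma(t,e^{-\hy/4})\ge\tfrac45\,\sigma(\hy/4)\ge\sigma(\hy)/20 .\]
This improves \eqref{B3} and closes the bootstrap.
\end{proof}

\section{Regularity of the fixed point}\label{Sec.reg}
The results of Section \ref{Sec.transport} now hold on $[0,T']$. From here on $K$ may depend on $Y_0$, but still not on $T'$.

\begin{proof}[Proof of Proposition \ref{Prop.main}(2)]
Let $c_i\ne0$ and $r_i\le\delta$, with $\delta$ small. Then $t_i>0$, since $z_i\ge e^{-3Y_0}$. By \eqref{release} and Lemma \ref{Lem.axis},
\[e^{-Cy_i}\le v(\tilde x_i(t_i))\lesssim v(x_i)\le\delta .\]
So $y_i\to\infty$ as $\delta\to0$. As $y_i\le2Y(t_i)$, also $T-t_i=o(1)$. The same holds for $j$.

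Let $t=\min\{t_i,t_j\}$. By (G3), the trajectories $\tilde z_i$ and $\tilde z_j$ satisfy $y\le3Y$ until their release. By \eqref{Sig} and \eqref{KOm} they satisfy $|\dot y|\le K\sigma(y)$ during that time. Hence $\int_y^\infty\dd s/\sigma=o(1)$ for both of them at time $t$. Lemma \ref{Lem.axis} applies to all trajectories on the axis between the two, and it gives
\[|\log(z_i/z_j)|=\Big|\int_{\ell(\tilde z_i(t))}^{\ell(\tilde z_j(t))}\mu\dd y\Big|\le K\Big|\int_{\ell(\tilde z_i(t))}^{\ell(\tilde z_j(t))}\frac{\dd y}{\sigma(y)}\Big|=o(1).\qedhere\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop.main}(3)]
Let $d=3$. By \eqref{B3} and \eqref{hyp} for $u-u_{\rm cl}$, it suffices to prove $|u^r_{\rm cl}|/r\le K\hy^{1/2}$.

Fix $x$. Let $\|\cdot\|_p$ denote the $L^p$ mean, with respect to $\dd r'\dd z'$, over the points close to $x$. By \eqref{u}, \eqref{H} and H\"older's inequality,
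\[\frac{|u^r_{\rm cl}|}r\lesssim\int_{x'\text{ close to }x}\frac{b'\omega'}{r\Delta}\dd r'\dd z'\lesssim\|b\omega\|_{9/4}.\]
By \eqref{modulus}, the datum satisfies \eqref{data3} with $L(s)=\sqrt s$. So \eqref{rearr} below gives $\|\omega\|_{5/2}\le K\ell(r)^{1/2}$. Let $I_\Om(\rho)=\int g_\rho b\Om\dd V$. By H\"older's inequality,
\[\|b\omega\|_{1/3}\le\|b'\omega'z'/r\|_1\,\|r/z'\|_{1/2}\lesssim I_\Om(|x|)\,r/|x| .\]
Interpolate, and use $\ell(r)\le y+\log(|x|/r)$. For some $c>0$ we get
\[|u^r_{\rm cl}|/r\le Ky^{1/2}I_\Om(|x|)^c .\]
By \eqref{B2}, this settles the case $y\le6Y(t)$.

If $y\ge6Y(t)$, use \eqref{dI} without $m$ on $[0,t]$, with $\rho=|x|$. By \eqref{B3} and Lemma \ref{Lem.profile}, both integrands are nonpositive inside the ball of radius $\rho_1=e^{-3Y(t)}$. Also $b\Om$ vanishes there at time $0$. Outside this ball, $g_\rho\lesssim e^{-y/4}g_{\rho_1}$. Hence $I_\Om(|x|)\le KY(t)^2e^{-y/4}$, which settles the remaining case.
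\end{proof}

\section{Global regularity in three dimensions}\label{Sec.global}
We now assume \eqref{data3} and regard $\Om=\omega/r$ as a function on $\R^3$. Constants may depend on the datum and on $L$. Let $\omega_0$ be supported in $\{r\le R_0,\ |z|\le R_0\}$. We write $L_R=L(\ell(R))$, and $B(\zeta,R)$ is the ball of radius $R$ about $\zeta e_z$.

\subsection{Estimates near the axis}
Let $E$ be a set of particles of volume at most $V$. Suppose that those carrying vorticity have initial heights in a set of measure at most $\nu$. Then
\begin{equation}\label{rearr}
\int_E|\Om|^p\dd x\lesssim V(\nu/V)^{p/3}L_V^p,\qquad p\in\{1,5/2\}.
\end{equation}
To see this, we may assume $\nu\le2R_0$. Compute the integral at time $0$, use $|\Om_0|\lesssim r^{-2/3}L_r$, and split at $r=(V/\nu)^{1/2}$.

With $k(r,z)=\frac3{8\pi}r^2z\,(r^2+z^2)^{-5/2}$, define
\begin{gather*}
\Sigma(\zeta,R)=\int_{B(\zeta,R)^c}k(r,z-\zeta)\,\Om\dd x,\qquad
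a(\zeta,R)=R\Big(R^{-3}\int_{B(\zeta,R)}|\Om|^{5/2}\dd x\Big)^{2/5},\\
a^*(\zeta,R)=\sum_{j\ge1}2^{-j}a(\zeta,2^jR).
\end{gather*}
By \eqref{rearr}, $a+a^*\lesssim L_R$. Moreover $a\lesssim\nu^{1/3}L_R$ if $E=B(\zeta,R)$ is as above. The bounds $|k|\lesssim|x|^{-2}$ and $|\nabla k|\lesssim|x|^{-3}$ give $|\Sigma|\lesssim1$ for $R\gtrsim1$, and
\begin{equation}\label{shift}
|\Sigma(\zeta,R)-\Sigma(\zeta',R')|\lesssim a^*(\zeta,R)\qquad\text{if }|\zeta-\zeta'|\lesssim R\sim R' .
\end{equation}

\begin{lemma}\label{Lem.linear}
On $\overline{B(\zeta,R)}$,
\[\big|u^r-\Sigma(\zeta,R)\,r\big|+\big|u^z-u^z(0,\zeta)+2\Sigma(\zeta,R)(z-\zeta)\big|\lesssim R\,a^*(\zeta,R).\]
In particular,
\begin{equation}\label{local}
|u^r/r-\Sigma(z,r)|+|u^z(r,z)-u^z(0,z)|/r\lesssim a^*(z,r).
\end{equation}
\end{lemma}

\begin{proof}
We use the Biot--Savart law. The angular average of $r'|x-x'|^{-2}$ is at most $1/\Delta$, where $\Delta$ is the distance in the $(r,z)$ plane. By H\"older's inequality, the vorticity in $B(\zeta,2R)$ induces a velocity of size at most $CRa(\zeta,2R)$. The velocity induced by the rest has gradient $\Sigma(\zeta,2R)\operatorname{diag}(1,1,-2)$ at the center. Its second derivatives on $B(\zeta,R)$ are at most $Ca^*(\zeta,R)/R$. Taylor's formula and \eqref{shift} finish the proof.
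\end{proof}

\subsection{Proof of Theorem \ref{Thm.sharp}}
Suppose that $T_*<\infty$ and that $\kappa(t):=\|(u^r/r)_-\|_\infty$ is integrable on $(0,T_*)$. Constants may now depend on $T_*$ and $\int\kappa$. We show that $\omega$ stays bounded, which is a contradiction.

\smallskip\noindent\textbf{Step 1.} \emph{Thin tubes follow the axis.}
Along trajectories, $r(s)\lesssim r(t)$ for $s\le t$. On the axis, $\pa_zu^z=-2\pa_ru^r\le2\kappa$. Let $Z(t,z_0)$ be the flow on the axis. By \eqref{local}, a particle with initial height $z_0$ satisfies $\ddt|z-Z|\le2\kappa|z-Z|+CrL_r$. Therefore
\begin{equation}\label{follow}
r(t)\le R\le1\quad\Longrightarrow\quad |z(s)-Z(s,z_0)|\lesssim RL_R\quad\text{for }s\le t .
\end{equation}

\noindent\textbf{Step 2.} \emph{A barrier.}
For a closed interval $J\subset[-R_0,R_0]$, let $S(t,J)=\log(|J|/|Z(t,J)|)$. For a single point this means $-\log\pa_{z_0}Z$. Let $\Phi(s)=\int_1^s(s'L(s'))^{-3/4}\dd s'$ for $s\ge1$, and $\Phi=0$ for $s\le1$. We claim that, for large $\Lambda$ and $S_0$,
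\begin{equation}\label{barrier}
\Phi(S(t,J))+|J|<\Lambda t+\Phi(S_0)+2R_0\qquad\text{for all }J\text{ and all }t<T_* .
\end{equation}
This claim implies the theorem. Indeed, $\Phi$ is unbounded, so $S(t,J)\le C$. By \eqref{follow}, the vorticity in any ball $B(\zeta,R)$ with $R\le1$ then has initial heights in an interval of length $CRL_R$. Thus $a(\zeta,R)\lesssim R^{1/4}$. By \eqref{shift} and \eqref{local}, $u^r/r$ is bounded, and so is $\omega$.

Suppose that \eqref{barrier} first fails at $(t_1,J)$. Put $S=S(t_1,J)\ge S_0$. For $t\le t_1$ and $J'\supset J$,
\begin{equation}\label{contact}
\Phi(S(t,J'))+|J'\setminus J|+\Lambda(t_1-t)\le\Phi(S).
\end{equation}
Abbreviate $L=L(S)$, fix a small $\delta>0$, and set
\[\nu=S^{1/4}L^{-3/4},\qquad \tau=2\nu/\Lambda,\qquad M=\delta S/\tau,\qquad t_0=(t_1-\tau)_+ .\]
Since $L\lesssim\sqrt S$, we have $L\tau\lesssim S^{3/8}$. Since $\Phi(S)-\Phi(S/2)\le2\nu$, we have $S(t_0,J)\le S/2$. We shall show that $S(\cdot,J)$ cannot gain $S/2$ on $[t_0,t_1]$.

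\smallskip\noindent\textbf{Step 3.} \emph{The origin of nearby vorticity.}
Write $Z(t,J)=[\zeta,\zeta+h]$, and let $R=e^{-j}\ge h$ with $j\ge0$ an integer. Take a particle in $B(\zeta,R)$ that carries vorticity and has initial height $z_0$. Let $J'$ be the convex hull of $J$ and $z_0$. By \eqref{follow}, $|Z(t,J')|\lesssim R^{3/4}$. So either $|J'|\lesssim R^{1/4}$ or $S(t,J')\ge j/2$. By \eqref{contact},
\begin{equation}\label{origin}
\begin{aligned}
a(\zeta,R)&\lesssim R^{1/12}L_R&&\text{if }j>2S,\\
\operatorname{dist}(z_0,J)&\le\nu_j:=CS^{1/4}L_R^{-3/4}&&\text{if }j\le2S .
\end{aligned}
\end{equation}
In particular, $a(\zeta,R)\lesssim L$ for all $R\ge h$, and the scales $j>2S$ contribute $O(1)$ to $\Sigma(\zeta,h)$.

Call $j$ \emph{active} at time $t$ if $j\le2S$, $e^{-j}\ge h$ and $\Sigma(\zeta,e^{-j})\ge M$. We use Lemma \ref{Lem.linear} and sum the increments of $\Sigma$ inward from the last inactive scale among those with $j\le2S$ and $e^{-j}\ge h$. This gives
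\begin{equation}\label{dS}
\ddt S(t,J)\le2\Sigma(\zeta,h)+CL\le2M+CL+C\sum_{j\text{ active}}A_j,
\end{equation}
where
\[A_j=R^{-2}\int_{B(\zeta,R)}(r/R)^2\,|\Om|\dd x,\qquad R=e^{-j}.\]

\noindent\textbf{Step 4.} \emph{Each particle contributes for a short time.}
Fix $j\le2S$. If $j$ is active, Lemma \ref{Lem.linear} gives $u^r\ge Mr-CRL$ in $B(\zeta,R)$. Hence $\ddt r^2\ge Mr^2-CR^2L^2/M$ there. At all times, $\ddt\min\{r,R\}^2\ge-2\kappa R^2$. Also $L^2\tau\le M$ for large $S_0$. So every particle satisfies
\begin{equation}\label{stay}
\int_{t_0}^{t_1}\mathbf 1_{j\text{ active}}\,\mathbf 1_{B(\zeta,R)}\,(r/R)^2\dd t\lesssim1/M .
\end{equation}

The particles that enter $B(\zeta,R)$ at an active time fall into three classes.
\begin{itemize}
\item Those with $|\Om|\le\delta/(\tau R)$ contribute at most $C\delta/\tau$ to $A_j$.
\item Consider the others with $z_0\notin J$. Initial radii $r_0\le R^3$ contribute at most $CR^2$ to $\int|\Om|$. For $r_0\ge R^3$ we have $|\Om_0|\lesssim r_0^{-2/3}L_R$. By \eqref{origin}, the integral of $|\Om|$ over this class is at most
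\[CR^2+C\nu_jL_R^3(\tau R/\delta)^2\lesssim R^2\big(1+\nu L^3\tau^2\delta^{-2}\big).\]
\item Consider those with $z_0\in J$, at the first time in $[t_0,t_1]$ when $h\le R$. By Step 1, they all lie in $\{r\lesssim R,\ |z-\zeta|\lesssim RL\}$. By \eqref{rearr}, the integral of $|\Om|$ over this class is at most $CR^2L^{5/3}$.
\end{itemize}
Apply \eqref{stay} to the last two classes. Since $\nu^4L^3=S$,
\[\int_{t_0}^{t_1}\mathbf 1_{j\text{ active}}\,A_j\dd t\lesssim\delta+\frac{\nu L^3\tau^3}{\delta^3S}+\frac{L^{5/3}\tau}{\delta S}\lesssim\delta+(\Lambda\delta)^{-3}+\delta^{-1}S^{-7/24}.\]
Now integrate \eqref{dS}:
\[S/2\le CS\big(\delta+(\Lambda\delta)^{-3}+\delta^{-1}S^{-7/24}\big).\]
This is false if we choose $\delta$ small, then $\Lambda$ large, and then $S_0$ large. So \eqref{barrier} holds. \qed

\subsection{Proof of Theorem \ref{Thm.global}}
Let $S$ be large, and put $L=L(S)$. Suppose that $r(t)\le e^Sr(0)$ along all trajectories for $t\le t_1$. We claim that there is $\delta>0$, independent of $S$, such that every trajectory satisfies
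\begin{equation}\label{osc}
\operatorname*{osc}_{[t_0,t_1]}\log r\lesssim S^{3/4}\qquad\text{if }0\le t_1-t_0\le\delta/L .
\end{equation}
The maximal stretching then needs a time at least $cS^{1/4}/L(S)$ to grow from $e^{S/2}$ to $e^S$. By hypothesis, these times have infinite sum over dyadic $S$. So the stretching, and with it $\omega$, is bounded on bounded time intervals. It remains to prove \eqref{osc}.

\smallskip\noindent\textbf{Step 1.} \emph{Reductions.}
Since $|\Om_0|\lesssim r^{-3/4}$, we have $|\Om|\lesssim e^Sr^{-3/4}$ and $a(\zeta,R)\lesssim e^SR^{1/4}$. So the scales $R\le e^{-4S}$ contribute $O(1)$ to $\Sigma$, and $a\lesssim L$ at all scales.

Write $\Om=\Om_1+\Om_2$, where $\Om_2$ is carried by the particles with initial radius at most $e^{-16S}$. Then
\[\|\Om_1\|_{L^3}\lesssim S^{1/3}L,\qquad \|\Om_2\|_{L^{5/2}}\lesssim e^{-4S/5}.\]
By H\"older's inequality, $\Om_2$ contributes $O(1)$ to $\Sigma(\zeta,R)$ for $R\ge e^{-4S}$.

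Fix a trajectory $(\bar r(t),\zeta(t))$. Let $\Sigma_1(R)$ be the contribution of $\Om_1$ to $\Sigma(\zeta(t),R)$. Put
\[R_*=\max\Big\{e^{-4S},\max_{[t_0,t_1]}\bar r\Big\},\qquad Q=\sup_{R\ge R_*}\|\Sigma_1(R)\|_{L^2(t_0,t_1)}<\infty .\]
By \eqref{shift} and \eqref{local},
\[\Big|\ddt\log\bar r-\Sigma_1(R_*)\Big|\lesssim L\,(1+\operatorname{osc}\log\bar r).\]
For small $\delta$, the bound \eqref{osc} thus follows from
\begin{equation}\label{Q}
Q^2\lesssim S^{3/2}L .
\end{equation}

\noindent\textbf{Step 2.} \emph{The moving frame.}
Measure $z$ from $\zeta(t)$, and let $\rho=|x|$. By Lemma \ref{Lem.linear}, particles with $\rho\ge R_*$ obey
\[\dot r=(\Sigma_1(\rho)+\mathsf e)\,r,\qquad \dot z=-2\Sigma_1(\rho)z+O(L\rho),\]
where, by \eqref{shift} and \eqref{local},
\[|\mathsf e|\lesssim L+\sum_{R\text{ dyadic},\ r\le R\le\rho}a(\zeta+z,R).\]
Let $R_*\le\rho\le1$ and $R\lesssim\rho$. Apply \eqref{rearr} to a cylinder of radius $R$ and length $C\rho$. It shows that the $L^{5/2}$ mean of $a(\zeta+z,R)$ over $|z|\lesssim\rho$ is at most $C(R/\rho)^{1/3}L_R$. Summing in $R$, we get for each fixed $r$
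\begin{equation}\label{e}
\int_{|x|\sim\rho}|\mathsf e|^{3/2}\dd z\lesssim\rho L^{3/2}.
\end{equation}

\noindent\textbf{Step 3.} \emph{An energy identity for the strain.}
Let $\cH=r\pa_r-2z\pa_z$ and
\[g_0=-\int_0^\infty k(e^sr,e^{-2s}z)\dd s=-\frac3{8\pi}r^2z\int_0^\infty\frac{\dd s}{(e^{2s}r^2+e^{-4s}z^2)^{5/2}}.\]
Then $\cH g_0=k$. The function $g_0$ is smooth for $r>0$ and homogeneous of degree $-2$. The last integral is at most $C(r^2|z|)^{-5/3}$. Hence
\[|g_0|+r|\pa_rg_0|+\rho|\pa_zg_0|\lesssim\Gamma:=r^{-4/3}\rho^{-2/3}.\]
Fix $R\in[R_*,\frac1{10}]$; for larger $R$ we have $|\Sigma_1|\lesssim1$. Let $D=S^{3/4}$ and
\[g=g_0\,\chi(\rho)\,\eta\big(D^{-1}\log(\rho/r)\big).\]
Here $\chi$ is supported in $[R,1]$, equals $1$ on $[2R,\frac12]$, and has $|\rho\chi'|\lesssim1$. As before, $\eta$ is Lipschitz, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.

The support of $g$ meets $O(S)$ dyadic annuli, and the integral of $\Gamma^{3/2}$ over its part in each of them is $O(D)$. By H\"older's inequality and \eqref{e},
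\[\Big|\int g\,\Om_1\dd x\Big|\lesssim SD^{2/3}L=S^{3/2}L,\]
and
\[\ddt\int g\,\Om_1\dd x=\int\Sigma_1(\rho)\,\cH g\;\Om_1\dd x+O(S^{3/2}L^2).\]
Write $\cH g=k\mathbf 1_{R<\rho<1}+f$. The first term gives an exact square:
\[\int_{R<\rho<1}\Sigma_1(\rho)\,k\,\Om_1\dd x=\tfrac12\Sigma_1(R)^2-\tfrac12\Sigma_1(1)^2 .\]

We turn to $f$. On the two annuli where $\chi$ varies, apply \eqref{rearr} to each of the $O(D)$ dyadic cylinders that meet the support of $g$. This gives $\int|f\Om_1|\lesssim DL$ there. On every other annulus, $\int|f|^{3/2}\lesssim D^{-1/2}$. By H\"older's inequality and \eqref{shift}, these other annuli contribute at most $CSD^{-1/3}L$ times the quadratic mean of $|\Sigma_1|+L$ over $O(S)$ fixed radii. Since $SD^{-1/3}=D=S^{3/4}$,
\[\int_{t_0}^{t_1}\!\!\int|\Sigma_1f\,\Om_1|\dd x\dd t\lesssim S^{3/4}L\,\big(L^{-1/2}Q+1\big).\]
Integrate the identity in time and take the supremum over $R$. We obtain
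\[Q^2\lesssim S^{3/2}L+S^{3/4}L^{1/2}Q,\]
which proves \eqref{Q}. \qed

\end{document}
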